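# The asymptotic genus of an ergodic flow is half its absolute helicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a $C^1$ vector field on $S^3$ and a non-periodic ergodic invariant measure, we prove that the Seifert genus of a typical closed-up orbit of duration $T$ is $\frac12|H|T^2+o(T^2)$, where $H$ is the helicity. This answers a question of Dehornoy. The formula was known for right- and left-handed flows and was expected to fail in general. For non-ergodic measures we prove upper and lower bounds, and show that both can be attained for the same measure.

## 1. Introduction

Arnold [A] showed that helicity is the asymptotic linking number of long orbits. This leads to the question of which knot invariants have an asymptotic value on the knots $K(x,T)$ obtained by following the orbit of $x$ for time $T$ and closing with a geodesic.

**Previous results.** For ergodic volume-preserving fields, such limits exist and are functions of helicity for the signature (Gambaudo–Ghys [GG]) and for Vassiliev invariants (Baader–Marché [BM]). Baader [B] proved that the slice genus $g_4$ grows like $\frac12|H|T^2$, for smooth ergodic volume-preserving fields with zeros of Morse type.

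The Seifert genus $g$ is harder, because one crossing change can alter it by an arbitrary amount. Whether $g(K(x,T))/T^2$ converges is Question 5.4 of Dehornoy [D], restated as an open problem by Dehornoy and Rechtman [DR]. The best previous result is theirs. For a nonsingular right- or left-handed flow on a rational homology sphere, $g/T^2\to\frac12|H|$ along equidistributing periodic orbits. For general flows, such as Ghrist's flow containing all knot types, they expected a strictly larger limit.

**Setting.** Let $X$ be a $C^1$ vector field on the unit sphere $S^3\subset\mathbb R^4$, with flow $\phi^t$. It may have any set of zeros. Flows on compact domains of $\mathbb R^3$ are included by central projection, which sends segments to geodesics. Knots are piecewise $C^2$, without cusps.

The Gauss linking form of $S^3$ is
$$G(x,\xi;y,\eta)=\pm k(\alpha)\det(x,\xi,y,\eta),\qquad k(\alpha)=\frac{(\pi-\alpha)\cos\alpha+\sin\alpha}{4\pi^2\sin^3\alpha},$$
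where $\alpha=d(x,y)$. It is smooth off the diagonal. With the appropriate fixed sign, its integral over two disjoint loops is their linking number [DG, Theorem 1].

Call an invariant probability measure $\mu$ *diffuse* if every orbit, including every fixed point, has measure zero. An ergodic measure is diffuse unless it is carried by a fixed point or a periodic orbit. For diffuse $\mu$, put
$$\Gamma(x,y)=G(x,X(x);y,X(y)),\qquad u(y)=\int\Gamma(x,y)\,d\mu(x),\qquad H(\mu)=\int u\,d\mu .$$
These integrals converge absolutely (Section 2), and $H(\mu)$ is the helicity. Let $P$ be the Birkhoff time-average operator on $L^1(\mu)$. The function $\lambda_\mu=Pu$ is the asymptotic linking of an orbit with $\mu$. Its mean is $H(\mu)$, and it is constant if $\mu$ is ergodic.

**Theorem A.** *Let $\mu$ be ergodic and diffuse. Then*
$$\lim\frac{g(K)}{T^2}=\lim\frac{g_4(K)}{T^2}=\frac{|H(\mu)|}{2}$$
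*in each of the following cases.*

1. *$K$ runs through periodic orbits of least period $T\to\infty$ that equidistribute to $\mu$.*
2. *$K=K(x,T)$ for $\mu$-almost any $x$, and $T\to\infty$ through the times at which this is a knot, omitting a set of times of density zero. If $X$ is real-analytic, no times need be omitted.*
3. *$x$ is $\mu$-almost any point, $T\to\infty$ without restriction, and the orbit arc is closed by two geodesics through a point $z_T$. This point may be chosen freely in a set whose volume tends to that of $S^3$.*

By ergodic decomposition, the asymptotic genus of any volume-preserving field therefore exists, in this sense, at almost every non-periodic point $x$. It equals $\frac12|H(\mu_x)|$, where $\mu_x$ is the ergodic component of $x$.

Some condition on the closing path is necessary, since a short arc can contain a knot of any genus. An *orbit knot* $K_n$ consists of an arc $(\phi^tx_n)_{0\le t\le T_n}$ and a possibly empty closing path $c_n$. A sequence of orbit knots is *admissible* if $T_n\to\infty$, the paths $c_n$ have bounded length, total curvature and number of corners, and
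$$\int_{c_n}\int_{K_n}|G|=o(T_n^2).$$
We write $K_n\to\mu$ if the normalized time measures on the orbit arcs converge weakly to $\mu$.

**Theorem B.** *If $K_n\to\mu$ is admissible and $\mu$ is diffuse, then*
$$\frac12\left|\int\lambda_\mu\,d\mu\right|\le\liminf\frac{g_4(K_n)}{T_n^2}\le\limsup\frac{g(K_n)}{T_n^2}\le\frac12\int|\lambda_\mu|\,d\mu .$$

**Theorem C.** *There are a smooth flow on $S^3$ and a diffuse measure $\mu$ for which the two bounds differ, and each is the limit of $g(K_n)/T_n^2$ for a sequence of periodic orbits $K_n\to\mu$.*

The main new result is the upper bound in Theorem B. The lower bound extends the one contained in Baader's theorem to singular measures and arbitrary zeros. We do not treat homology spheres other than $S^3$.

**Method.** Brandenbursky and Kędra [BK] showed that closing braids is additive up to an error linear in the number of strands, and that $2g_4$ is bounded by a conjugation-invariant word norm. We work in the knot group, where a similar conjugation-invariant norm bounds $2g$. Reordering the pieces of an orbit costs only $O(T)$ in this norm. We can therefore replace a long orbit by a power of a fixed knot, whose norm is estimated by the ergodic theorem.

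Constants $C$ may depend on $X$ and on the bounds for the closing paths. Subscripts indicate further dependence.

## 2. Estimates near the diagonal

Write $\kappa$ for total curvature in Euclidean space, including exterior angles. The first lemma is classical; compare [EWW].

**Lemma 1.** *For a regular piecewise $C^2$ arc $y$ in $\mathbb R^m$ and any point $x$,*
$$\int\frac{|(y-x)\wedge y'|}{|y-x|^2}\,dt\le\pi+\kappa(y).$$

*Proof.* The integrand is the speed of $e=(y-x)/|y-x|$. Let $\psi\in[0,\pi]$ be the angle between $e$ and the unit tangent $\tau$. Since $e$ moves directly towards $\tau$, we have $\psi'\le|\tau'|-|e'|$ almost everywhere. At a corner, $\psi$ increases by at most the exterior angle. At a passage through $x$ it jumps down. Now integrate. ∎

Let $\Lambda>0$ be a Lipschitz constant of $X:S^3\to\mathbb R^4$. Orbits satisfy $|y''|\le\Lambda|y'|$, so an admissible $K_n$ has length and total curvature $O(T_n)$. Put
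$$J(x;y,\eta)=\frac{|x\wedge y\wedge\eta|}{|x-y|^2}.$$
Since $|x\wedge y\wedge\eta|\le|(y-x)\wedge\eta|$, every arc $b$ in $S^3$ satisfies
$$\int_bJ(x;\cdot)\le\pi+\kappa(b).\tag{1}$$
Also $k(\alpha)\le C\alpha^{-3}$, and $\xi$ can be replaced by $\xi-\eta$ in the determinant. Hence
$$|G|\le C\frac{|\xi||\eta|}{|x-y|^2},\qquad |G|\le C\frac{|\xi-\eta|}{|x-y|}J(x;y,\eta).\tag{2}$$
In particular, $|\Gamma(x,y)|\le CJ(x;y,X(y))$.

Let $R_r$ be the closed set of pairs $(x,y)$ with $d(x,\phi^{[-1,1]}y)\le r$, and put $\omega(r)=(\mu\times\mu)(R_r)$. Since $\mu$ is diffuse, $\omega(r)\to0$ as $r\to0$.

**Lemma 2.** *Suppose $F\ge0$ and $\int_0^1F(x,\phi^ty)\,dt\le A$ for all $x,y$. Let $\nu$ be an invariant probability measure, or the normalized time measure of an orbit arc of duration at least $1$. Then*
$$\iint_{d(x,y)\le r}F\,d\nu\,d\nu\le2A\,(\nu\times\nu)(R_r).$$

*Proof.* Fix $x$. For an orbit arc, divide time into intervals with lengths in $[\frac12,1]$. Each contributes at most $A$ to the time integral. It contributes only if $(x,y)\in R_r$ for all of its points $y$. For invariant $\nu$, first replace the integrand by its average over $\phi^ty$, $0\le t\le1$, and argue in the same way. ∎

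By (1), the lemma applies to $J$ and $|\Gamma|$. Thus $\Gamma\in L^1(\mu\times\mu)$; compare [CI]. Cutting off near the diagonal also shows that
$$\iint\Gamma\,d\nu_n\,d\nu_n\to H(\mu)\tag{3}$$
whenever measures $\nu_n$ of either kind converge to $\mu$.

For a knot $K$, with $x=K(s)$ and $y=K(t)$, define
$$\operatorname{Wr}(K)=\iint G(x,x';y,y')\,ds\,dt,$$
$$Q_r(K)=\iint_{d(x,y)\le r}\bigl(|G(x,x';y,y')|+|x'|J(x;y,y')\bigr)\,ds\,dt .$$
Pairs involving $c_n$ contribute $o(T_n^2)$ to these integrals, by admissibility and (1). So, under the hypotheses of Theorem B,
$$\frac{\operatorname{Wr}(K_n)}{T_n^2}\to H(\mu),\qquad \limsup_n\frac{Q_r(K_n)}{T_n^2}\le C\omega(r).\tag{4}$$

## 3. The lower bound

We use Rudolph's inequality $tb\le2g_4-1$ for Legendrian knots [R]. Recall that a front is a diagram with cusps in place of vertical tangencies, in which the overstrand has the smaller slope at every crossing. Its invariant $tb$ is its writhe minus half its number of cusps.

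**Lemma 3.** *Suppose the projection of a knot $K\subset\mathbb R^3$ to the $xy$-plane is a generic diagram with writhe $W$ and with $b$ tangencies parallel to the $y$-axis. Suppose finitely many planes $z=\mathrm{const}$ meet $K$ transversally in a total of $s$ points. Let $c$ be the number of crossings whose two strands are not separated by any of these planes. Then*
$$2g_4(K)\ge|W|-c-b-2s .$$

*Proof.* After a perturbation, the $s$ points have distinct, generic $x$-coordinates, and $x'\ne0$ at each. Let $\psi(z)$ be a smooth nondecreasing function that increases by a large constant across a tiny interval around each plane and is locally constant elsewhere. Apply the isotopy
$$(x,y,z)\mapsto(x,y+t\psi(z),z),\qquad0\le t\le1.$$
The projection stays immersed, so the writhe is unchanged.

The diagrams of the slabs now lie in disjoint strips. They are joined by $s$ disjoint segments nearly parallel to the $y$-axis. The lower half of each segment passes over everything it meets, and the upper half passes under everything it meets. Move its midpoint slightly to the left. The lower half then has very negative slope, and the upper half has very positive slope.

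All crossings on these segments now obey the rule for fronts. There are at most $b+3s$ vertical tangencies, which we replace by cusps. Each of the $c$ remaining crossings can be made to obey the rule by inserting a zigzag with two cusps.

Thus $K$ has a front with $tb\ge W-c-(b+3s)/2$. Apply Rudolph's inequality, and repeat for the mirror image. ∎

**Lemma 4.** *For a knot $K\subset S^3$ with $j$ corners and $0<r\le1$,*
$$2g_4(K)\ge|\operatorname{Wr}(K)|-C\bigl(Q_r(K)+\operatorname{len}(K)/r+\kappa(K)+j\bigr).$$

*Proof.* Choose a uniformly random orthonormal frame $e_1,\dots,e_4$. Project $K$ along geodesics to the sphere of directions at $e_1$, using $-d(e_1,\cdot)$ as height. Almost surely we obtain a diagram in the annulus with angular coordinate
$$\vartheta=\arg(\langle\cdot,e_3\rangle+i\langle\cdot,e_4\rangle).$$

A crossing is a pair $x,y\in K$ with $y$ on the minimizing geodesic from $x$ to $e_1$. Send $(x,y,\theta)$ to the point at distance $\theta\in(\alpha,\pi)$ from $x$ on the geodesic through $y$. This map has Jacobian
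$$\pm\frac{\sin\theta\,\sin(\theta-\alpha)}{\sin^3\alpha}\det(x,x',y,y').$$
Its integral in $\theta$, divided by $\operatorname{vol}S^3=2\pi^2$, is $G$. By the area formula, the expected writhe is $\operatorname{Wr}(K)$. Likewise, the expected number of crossings with height difference at most $r$ is at most $Q_r(K)$.

Take height levels with spacing $r$ and a random offset. On average they meet $K$ at most $\operatorname{len}(K)/r$ times.

Next we count critical points of $\vartheta|_K$. Regard the random plane $\operatorname{span}(e_3,e_4)$ as spanned by independent uniform unit vectors $a,b$. Critical points are the zeros of $\langle\zeta,b\rangle$, where $\zeta=\langle x,a\rangle\tau-\langle\tau,a\rangle x$ and $\tau$ is the unit tangent. By Crofton's formula, their expected number is at most $C\,\mathbb E\int|\zeta'|/|\zeta|$. Here $|\zeta'|\le|\tau'|$. Also $|\zeta|$ is the length of the projection of $a$ to a 2-plane, so $\mathbb E|\zeta|^{-1}$ is a finite constant. The expected number is therefore at most $C\kappa(K)$.

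Cut the annulus along $\vartheta=0$ and lay it flat, with $\vartheta$ as first coordinate. Reconnect the cut strands by nested arcs, each at constant height. On average there are at most $C\operatorname{len}(K)$ such arcs. Each adds two vertical tangencies and no crossings. Round the corners, perturb to a generic diagram, apply Lemma 3 and take expectations. ∎

Apply Lemma 4 to $K_n$ and divide by $T_n^2$. Let $n\to\infty$ and then $r\to0$. By (4), this proves the lower bound in Theorem B.

## 4. The upper bound

### 4.1. A conjugation-invariant norm

For $a\in\pi_1(S^3\setminus K)$, let $\|a\|_K$ be the least value of $m+2h$ such that $a$ is a product of $m$ conjugates of meridians or their inverses and $h$ commutators. This norm is conjugation-invariant, so it is defined on free loops. The version without commutators, evaluated on longitudes, is studied in [GW].

Puncturing surfaces at their intersections with $K$ gives two facts.

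- If $a$ bounds a singular oriented surface of genus $h$ meeting $K$ transversally $m$ times, then $\|a\|_K\le m+2h$.
- A homotopy meeting $K$ transversally $m$ times changes the norm by at most $m$.

**Lemma 5.** *Every parallel copy $K'$ of $K$, with any framing, satisfies $2g(K)\le\|K'\|_K$.*

*Proof.* Assume $g(K)\ge1$, and let $E$ be the knot exterior. An expression for $K'$ gives a proper map to $E$ of a connected surface of genus $h$ with $m+1$ boundary circles. One maps to $K'$ and the others to meridians. The surface therefore represents a generator of $H_2(E,\partial E)$, whose Thurston norm is $2g(K)-1$. Gabai proved that the Thurston norm is unchanged if singular surfaces are allowed [Ga, Corollary 6.18]. Hence $2g(K)-1\le2h+m-1$. ∎

### 4.2. Averaging the norm

View $S^3$ as the unit quaternions. Fix $0<\delta\le1$, and let $q$ be uniformly distributed in the ball of radius $\delta$ about $1$. For any piecewise $C^1$ loop $a$, the translate $qa$ almost surely misses $K_n$. Define
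$$N_n(a)=\mathbb E\|qa\|_{K_n}.$$
On loops with a common base point, $N_n$ is subadditive and conjugation-invariant.

**Lemma 6.**

1. *Reordering a product of $m$ based loops changes $N_n$ by at most $2m$.*
2. *A piecewise $C^1$ homotopy of area $A$ changes $N_n$ by at most $C_\delta AT_n$.*
3. *$2g(K_n)\le N_n(K_n)+CQ_\delta(K_n)$.*

*Proof.* (1) Moving one factor to another position multiplies the product by one commutator.

(2) Let $F$ be the homotopy. Intersections of $qF$ with $K_n$ are the preimages of $q$ under $(z,t)\mapsto K_n(t)F(z)^{-1}$. The absolute Jacobian of this map has integral at most $A\operatorname{len}(K_n)$. The law of $q$ has density at most $C_\delta$, and almost every $q$ is a regular value. Apply the area formula.

(3) Write $q=\exp(t_0v)$, where $t_0\le\delta$ and $v$ is a uniform unit imaginary quaternion. For almost every $v$, the field $x\mapsto vx$ is nowhere tangent to $K_n$, and at each corner it is outside the span of the two tangents. So $\exp(tv)K_n$ is a parallel copy of $K_n$ for small $t>0$.

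As $t$ increases to $t_0$, intersections with $K_n$ correspond to pairs $x,y\in K_n$ with $d(x,y)\le\delta$ that are sent to $v$ by
$$(x,y)\mapsto\frac{\operatorname{Im}(yx^{-1})}{|\operatorname{Im}(yx^{-1})|}.$$
This map has absolute Jacobian $|\det(x,yx^{-1}x',y,y')|/\sin^3\alpha$. Since $|yx^{-1}x'-x'|\le\alpha|x'|$, the Jacobian is at most $C(|G|+|x'|J)$. The intersections are thus almost surely transverse, and their expected number is at most $CQ_\delta(K_n)$. Apply Lemma 5. ∎

### 4.3. Replacing a long orbit by a power of a shorter one

Pass to a subsequence along which $g(K_n)/T_n^2$ tends to its upper limit and the measures
$$\sigma_n=\frac1{T_n}\sum_{0\le i<\lfloor T_n\rfloor}\delta_{\phi^ix_n}$$
converge to a probability measure $\sigma$.

**Lemma 7.**
$$\limsup_n\frac{N_n(K_n)}{T_n^2}\le\liminf_m\,\limsup_n\frac{N_n(K_m)}{T_mT_n}.$$

*Proof.* Choose a base point $o$ such that $\Omega=S^3\setminus\{-o,\phi^{-1}(-o)\}$ has full $\sigma$-measure. For each $y$, fix a minimizing geodesic from $o$ to $y$. Let $\gamma_y$ be the loop that follows this geodesic, flows for time $1$, and returns along the geodesic chosen for $\phi^1y$.

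Up to conjugation and cancellation of backtracks, $K_n$ is the product of the loops $\gamma_{\phi^ix_n}$, $0\le i<\lfloor T_n\rfloor$, and one remainder loop. All the factors have bounded length, so they bound discs of bounded area.

Fix $\varepsilon>0$. Locally on $\Omega$, the loops $\gamma_y$ and $\gamma_{y'}$ are joined by a based homotopy of area $O(d(y,y'))$. Choose disjoint sets $B_1,\dots,B_s$ with $\sigma$-null boundaries and total measure above $1-\varepsilon$, such that this area is below $\varepsilon$ for any two points of the same set. For large $n$, we have $|\sigma_n(B_j)-\sigma(B_j)|<\varepsilon/s$ for every $j$.

Fix a large $m$ and put $l=\lfloor T_n/T_m\rfloor$. For large $n$, all but $C\varepsilon T_n$ of the factors of $K_n$ and of the power $K_m^{\,l}$ can be matched in pairs indexed by points of the same $B_j$.

We now use Lemma 6. Reordering costs $CT_n$. Replacing each matched factor costs $C_\delta\varepsilon T_n$. Inserting or deleting each unmatched factor costs $C_\delta T_n$. Hence
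$$N_n(K_n)\le l\,N_n(K_m)+CT_n+C_\delta\varepsilon T_n^2 .$$
Divide by $T_n^2$. Let $n\to\infty$, then $m\to\infty$, then $\varepsilon\to0$. ∎

### 4.4. The norm of a fixed knot

For a smooth knot $\gamma$, let $\beta_\gamma=\int_\gamma G$ be the 1-form on $S^3\setminus\gamma$ obtained by integrating in the first variable. Its periods are the linking numbers with $\gamma$. The next proof adapts Schwartzman's averaging of circle-valued functions along a flow [S].

**Lemma 8.** *For every smooth knot $\gamma$,*
$$\limsup_n\frac{N_n(\gamma)}{T_n}\le\mathbb E\,\|P(\beta_{q\gamma}(X))\|_{L^1(\mu)}.$$

*Proof.* Choose a smooth map $\theta:S^3\setminus\gamma\to\mathbb R/\mathbb Z$ that represents linking with $\gamma$ and is an angular coordinate in a tubular neighbourhood. Then $|d\theta|\le C_\gamma/d(\cdot,\gamma)$, so $d\theta$ is integrable for volume. Put $\theta_q(y)=\theta(q^{-1}y)$. For smooth $f:S^3\to\mathbb R$, define
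$$I_n(q,f)=\frac1{T_n}\int_{K_n}|d\theta_q+df|,\qquad I(q,f)=\int|d\theta_q(X)+Xf|\,d\mu .$$

*Step 1: convergence.* We claim that $\mathbb E|I_n(q,f)-I(q,f)|\to0$. If $d\theta$ is replaced by a continuous form $\chi$, this follows from $K_n\to\mu$. The replacement changes each of the two terms by at most $C_\delta\|d\theta-\chi\|_{L^1(\mathrm{vol})}$ in mean, which proves the claim.

Take a subsequence realizing the upper limit in the lemma. Refine it so that $I_n(q,f)\to I(q,f)$ almost surely for all $f$ in a countable $C^1$-dense set. Fix a typical $q$. Then $d\theta_q(X)$ and $\beta_{q\gamma}(X)$ lie in $L^1(\mu)$, the latter by (2). By Fubini, $q\gamma$ misses every $K_n$ and $\mu$-almost every orbit.

*Step 2: level surfaces.* Near $q\gamma$, the angular derivative of $\theta_q+f$ is positive. So the closure of each regular level is a compact oriented surface bounded by $q\gamma$. Discard its closed components.

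By Sard's theorem, there is a compact set of regular values of measure at least $1-\varepsilon$. On this set the genus is bounded by a number $h$ that is independent of $n$. The number of intersections of $K_n$ with a level has integral $T_nI_n(q,f)$ over all levels, and almost every level is transverse to $K_n$. Therefore
$$\|q\gamma\|_{K_n}\le2h+\frac{T_nI_n(q,f)}{1-\varepsilon}.\tag{5}$$
It follows that $\limsup_n\|q\gamma\|_{K_n}/T_n\le\inf_fI(q,f)$.

*Step 3: the choice of $f$.* For smooth $F$, the $C^1$ function $f=\int_0^L(1-t/L)\,F\circ\phi^t\,dt$ satisfies
$$F+Xf=\frac1L\int_0^LF\circ\phi^t\,dt .$$
Approximate $d\theta_q(X)$ in $L^1(\mu)$ by smooth $F$, and approximate $f$ in $C^1$ by functions in the dense set. The mean ergodic theorem gives
$$\inf_fI(q,f)\le\|P(d\theta_q(X))\|_{L^1(\mu)}.$$

The forms $d\theta_q$ and $\beta_{q\gamma}$ have the same periods, so their difference is $d\psi$ for a function $\psi$ on $S^3\setminus q\gamma$. The time averages $(\psi\circ\phi^L-\psi)/L$ of $X\psi$ tend to zero in measure, by invariance of $\mu$. Hence $P(d\theta_q(X))=P(\beta_{q\gamma}(X))$.

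*Step 4: expectation.* For $f=0$ and $\varepsilon=\frac12$, the number $h$ in (5) is independent of $q$. By Step 1, the variables $\|q\gamma\|_{K_n}/T_n$ are therefore uniformly integrable. The reverse Fatou lemma finishes the proof. ∎

### 4.5. End of the proof

Approximate $K_m$ by a smooth knot $K_m^*$ of length $O(T_m)$, joined to it by a homotopy of area at most $1$. By Lemma 6(2), we may use $K_m^*$ in place of $K_m$ in Lemma 7. Stokes' theorem and the length bound give
$$\frac1{T_m}\int_{K_m^*}\chi\to\int\chi(X)\,d\mu$$
for every continuous 1-form $\chi$. Put
$$\Gamma_q(x,y)=G(qx,qX(x);y,X(y)),\qquad u_q(y)=\int\Gamma_q(x,y)\,d\mu(x).$$

**Lemma 9.** *For fixed $\delta$, we have $\mathbb E\|T_m^{-1}\beta_{qK_m^*}(X)-u_q\|_{L^1(\mu)}\to0$ as $m\to\infty$. Moreover, $\mathbb E\|u_q-u\|_{L^1(\mu)}\to0$ as $\delta\to0$.*

*Proof.* For the first assertion, cut off $G$ continuously within distance $r$ of the diagonal. For the truncated kernel the convergence is pointwise and bounded. By (2), the discarded part contributes at most
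$$C\sup_{x,y}\mathbb E\bigl[\mathbf 1_{d(qx,y)\le r}\,d(qx,y)^{-2}\bigr]\le C_\delta r,$$
uniformly in $m$. Let $r\to0$.

For the second assertion, note that $|qX(x)-X(y)|\le C(\delta+d(qx,y))$. So (2) gives
$$|\Gamma_q(x,y)|\le CJ(qx;y,X(y))+\frac{C\delta|X(y)|}{d(qx,y)^2}.$$
By (1), the first term has bounded integral as $y$ runs over an orbit arc of duration $1$. The expectation of the second is at most $C\delta|X(y)|/(\delta+d(x,y))^2$.

Such an arc has bounded total curvature. It therefore splits into boundedly many pieces whose tangents stay within $\pi/3$ of a fixed direction, and its length in any ball of radius $s$ is at most $Cs$. Since $\int_0^\infty\delta(\delta+s)^{-2}ds=1$, we obtain
$$\int_0^1\mathbb E|\Gamma_q(x,\phi^ty)|\,dt\le C$$
uniformly in $x,y,\delta$.

By Lemma 2, the region $d(x,y)\le r$ contributes at most $C\omega(r)$ to $\iint\mathbb E|\Gamma_q-\Gamma|\,d\mu\,d\mu$. Outside it, $\Gamma_q\to\Gamma$ uniformly as $\delta\to0$. Let $\delta\to0$ and then $r\to0$. ∎

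Since $P$ is a contraction of $L^1(\mu)$, Lemmas 6–9 give
$$2\limsup_n\frac{g(K_n)}{T_n^2}\le C\omega(\delta)+\mathbb E\|Pu_q\|_1\le C\omega(\delta)+\|\lambda_\mu\|_1+\mathbb E\|u_q-u\|_1 .$$
Letting $\delta\to0$ completes the proof of Theorem B. ∎

## 5. Closing paths: proof of Theorem A

For ergodic $\mu$, the two bounds in Theorem B agree. Case 1 follows at once. Almost every orbit equidistributes to $\mu$, so in the other cases we only need to check admissibility.

A path made of at most two geodesics lies in a great 2-sphere, so $G$ vanishes on pairs of its points. For a great circle $\ell$ and an arc $y(t)$, let $w(t)$ be the component of $y(t)$ orthogonal to the plane of $\ell$. Put
$$V_\ell(y)=\int\frac{|w\wedge w'|}{|w|^2}\,dt .$$
This is the total angular variation of $y$ about $\ell$. It equals $\pi$ times the mean number of intersections, off $\ell$, of $y$ with a great sphere containing $\ell$.

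For $x$ moving along $\ell$ at unit speed, $|\det(x,x',y,y')|=|w\wedge w'|$ and $\int_\ell k\le C|w|^{-2}$. Thus $\int_\ell\int_y|G|\le CV_\ell(y)$. It suffices to show that $V_\ell=o(T^2)$ on the orbit arc, for the circles $\ell$ containing the closing geodesics.

**Two geodesics.** Let $\ell$ be a random great circle through a point $p$. By Crofton's formula, $\mathbb EV_\ell$ is the length of the orbit arc projected to the sphere of directions at $p$. This length is at most
$$C\int\bigl(J(p;\cdot)+J(-p;\cdot)\bigr)=O(T).$$
Apply this at both endpoints of the arc. For all $z_T$ outside a set of volume $O(T^{-1/2})$, both circles have $V_\ell\le T^{3/2}$. Almost every $z_T$ gives a knot. This proves case 3.

**Analytic fields.** By Gabrielov's theorem [Gv], the fibres of a projection of a compact semianalytic set have a bounded number of components. So the functions $t\mapsto\langle\phi^ty,v\rangle$, for $y,v\in S^3$, have a uniformly bounded number of isolated zeros in $[0,1]$. Hence $V_\ell=O(T)$ uniformly in $\ell$. This proves the analytic assertion in case 2.

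**One geodesic, general fields.** Every great circle is $\mu$-null. Indeed, only countably many nonconstant orbits can spend positive time in it, and these orbits and the zero set of $X$ are null. By Fubini, for almost every $x$ the function
$$\rho(y)=|x\wedge y\wedge X(y)|$$
is positive $\mu$-almost everywhere. Fix such an $x$ whose orbit $y_t=\phi^tx$ equidistributes.

Let $Y_t$ be the projection of $y_t$ to $x^\perp$, so that $|Y\wedge Y'|=\rho(y_t)$. Great circles through $x$ correspond to lines $e\subset x^\perp$, and $w$ is the component of $Y$ orthogonal to $e$. The closing geodesic at time $T$ corresponds to $e_T=\mathbb RY_T$.

Let $I$ be a time interval of length $h\le1$, and let $v$ be the maximal speed of $y_t$ on $I$. The speed is comparable to $v$ throughout $I$, and $|w''|\le\Lambda v$. Call $I$ *bad for $e$* if
$$|w'|\le2\Lambda vh\quad\text{and}\quad|w|\le4\Lambda vh^2\quad\text{throughout }I.\tag{6}$$
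If the first inequality fails somewhere, then $w|_I$ has total curvature at most $1$, and Lemma 1 gives $V_e(I)\le\pi+1$. If only the second fails, then $|w|\ge2\Lambda vh^2$ on $I$, and $V_e(I)\le1$. On a bad interval, $\rho\le Ch$.

Fix small $r,h_0>0$ and let $L$ be large. Divide $[0,L]$ into intervals with lengths in $[h_0/2,h_0]$. Those that are bad for no line contribute $O(L/h_0)$ to every $V_e$. The others have total length at most $\eta L$, where
$$\eta=\mu\{\rho\le Ch_0\}+h_0\longrightarrow0\quad\text{as }h_0\to0 .$$
Subdivide these into at most $C\eta L^2$ *short* intervals, of length at most $1/L$. If no short interval is bad for $e$, then
$$V_e([0,L])\le C\eta L^2.\tag{7}$$

We now show that this holds for $e=e_T$ for most $T\le L$. Let $\mathcal E$ consist of the lines spanned by those of $X(x),X(-x)$ that are nonzero. Suppose a short interval is bad for $e$. There are two cases.

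- Its orbit arc meets a sufficiently small neighbourhood, depending on $r$, of a point $\pm x$ where $X\ne0$. Then the first inequality in (6) puts $e$ within angle $r$ of $\mathcal E$.
- Otherwise $|X(y_t)|\le C_r|Y_t|$ on the interval. Then the second inequality confines $e$ to a ball of radius $C_rL^{-2}$ determined by the interval.

Discard the times $T$ at which $\rho(y_T)\le r$ or $e_T$ is within $r$ of $\mathcal E$. Their upper density tends to zero with $r$, by equidistribution and because great circles are null.

Near the remaining times, $e_T$ has speed at least $r/2$ and acceleration at most $C_r$. These times are therefore covered by $C_rL$ intervals on which $T\mapsto e_T$ is $C_r$-bi-Lipschitz. Each of the balls above is visited during a set of such times of measure at most $C_r/L$. All the balls together account for measure at most $C_r\eta L$.

Given $\varepsilon>0$, choose $r$ small and then $h_0$ small. By (7), for all large $L$ we have $V_{e_T}([0,L])\le\varepsilon L^2$ for every $T\le L$ outside a set of measure $\varepsilon L$. Thus $V_{e_T}([0,T])/T^2\to0$ in density. The usual diagonal argument gives convergence outside a single set of density zero. This completes case 2. ∎

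## 6. Sharpness: proof of Theorem C

Take a directed graph with two vertices $v_\pm$, two loops at each vertex, and one connecting edge in each direction. Embed it so that a great sphere $\Sigma$ separates the two pairs of loops and meets each connecting edge once.

Use the standard horseshoe construction. Replace each vertex by a square. Replace each edge by a flow tube that carries, in time $1$, a vertical strip of its initial square affinely onto a horizontal strip of its terminal square. Arrange that:

- the loops at $v_+$ form the Lorenz template;
- the flow along the loops at $v_-$ is its reflection in $\Sigma$;
- each orbit segment in a connecting tube crosses $\Sigma$ once, transversally.

Extend the field smoothly to $S^3$. The flow contains the suspension of the edge shift of the graph. Let $\mu_\pm$ be the suspended Bernoulli $(\frac12,\frac12)$ measures on the loops at $v_\pm$.

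A Lorenz orbit of period $n$ is a closed positive braid on $n$ strands, so $2g$ is its number of crossings minus $n-1$ [BW]. Each strand with itinerary beginning $LR$ crosses each strand with itinerary beginning $RL$. Orbits equidistributing to $\mu_+$ therefore have $2g\ge n^2/16-o(n^2)$. By Theorem A, $A:=|H(\mu_+)|>0$.

Reflection gives $H(\mu_-)=-H(\mu_+)$. The mixed integral $\iint\Gamma\,d\mu_+d\mu_-$ vanishes, since it is a limit of normalized linking numbers of orbits separated by $\Sigma$. For $\mu=\frac12(\mu_++\mu_-)$ we get $H(\mu)=0$ and $|\lambda_\mu|=A/2$. The bounds in Theorem B are $0$ and $A/4$.

**The upper bound is attained.** Let $K_n$ follow $n$ typical symbols at $v_+$, cross to $v_-$, follow $n$ typical symbols there, and return. Then $T_n=2n+2$ and $K_n\to\mu$.

The knot meets $\Sigma$ twice, so $K_n=K_n^+\#K_n^-$, where the orbit knots $K_n^\pm\to\mu_\pm$ are closed by a geodesic in $\Sigma$. Their orbit arcs stay a fixed distance from $\Sigma$, except for initial and final pieces that are uniformly transverse to it. By Lemma 1, $V_\ell=O(n)$ for every great circle $\ell\subset\Sigma$, so both sequences are admissible. Theorem B and additivity of genus give $g(K_n)=An^2+o(n^2)$. Hence $g(K_n)/T_n^2\to A/4$.

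**The lower bound is attained.** Let $\nu_j$, $j\ge2$, be the suspended stationary Markov measure that changes vertex with probability $1/j$ and otherwise chooses the two loops with equal probability. These measures are ergodic and diffuse, and $\nu_j\to\mu$. By (3), $H(\nu_j)\to0$.

Each $\nu_j$ is a limit of periodic orbits, along which $g/T^2\to\frac12|H(\nu_j)|$ by Theorem A. A diagonal sequence converges to $\mu$ and has $g/T^2\to0$. ∎
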